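\documentclass[10pt]{amsart}
\usepackage{amssymb}

\title[Eventual stability of almost all rational maps]{$p$-adic Julia sets and the eventual stability of almost all rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Jcal}{\mathcal{J}}
\newcommand{\Tcal}{\mathcal{T}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Kbar}{\overline{K}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\begin{abstract}
Given a rational function $f$ of degree $d\geq 2$ over a number field $K$, we study the Galois orbits of the backward paths from a point $\alpha$. Suppose that $f$ is not post-critically finite and that, at some finite place $v\nmid d!$, its Julia set does not lie in any finite extension of $K_v$. We show that there are then only finitely many orbits, for every non-periodic $\alpha$. It follows that the eventual stability conjecture of Jones and Levy, and Sookdeo's conjecture on integral points in backward orbits, hold at all base points for a density-one set of maps of each degree. The proof plays the local Galois action on the Julia set against the monodromy of the iterates, by means of an interpolation determinant.
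\end{abstract}

\maketitle

\section{Introduction}

Let $f\in K(z)$ be a rational function of degree $d\geq 2$ over a number field, and let $\alpha\in\PP^1(\Kbar)$. A \emph{backward path} from $\alpha$ is a sequence $(\alpha_n)_{n\geq 0}$ with $\alpha_0=\alpha$ and $f(\alpha_{n+1})=\alpha_n$. The group $\Gal(\Kbar/K(\alpha))$ permutes these paths, through the arboreal representation of Boston and Jones~\cite{bj}. Perhaps the most basic question about this action is whether it is \emph{nearly transitive} in the sense of Ingram~\cite{corr}, that is, whether it has finitely many orbits. This happens exactly when the number of irreducible factors of the numerator of $f^n(z)-\alpha$ is bounded~\cite[Proposition~2.2]{jl}, and the pair $(f,\alpha)$ is then called \emph{eventually stable}.

Jones and Levy~\cite[Conjecture~1.2]{jl} conjectured that $(f,\alpha)$ is eventually stable whenever $\alpha$ is not periodic. Some maps have to be excluded, since Tucker and Zhu~\cite{tz} have observed that the statement fails for $(z^6,-1)$. Even so, the expected answer is hard to establish. The finite index theorem of Bridy and Tucker~\cite{bt} for cubic polynomials over number fields, for instance, assumes eventual stability in addition to standard Diophantine conjectures.

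The main criteria in the literature are local. Ingram treats polynomials~\cite{blms}, and more generally correspondences $g(y)=f(x)$~\cite{corr}, when $\alpha$ is not integral at a suitable prime of good reduction. The Eisenstein-type criteria of~\cite{hjm} and~\cite[Theorem~1.7]{jl} likewise ask that $\alpha$ be close to a totally ramified fixed point. The result closest to ours is~\cite[Theorem~1.3]{jl}, which allows every non-periodic $\alpha$, but which needs $f$ to have purely inseparable good reduction at some prime, so that $d$ must be a prime power. Our aim is to prove the conjecture, at all base points simultaneously, for almost every map of every degree.

Write $f=[F_0:F_1]$, where $F_0$ and $F_1$ are binary forms of degree $d$ over $\Ocal_K$. Reducing these forms modulo a prime $\pf$, and cancelling their common factor, gives the \emph{reduced map} $\tilde f$. Densities are computed by fixing an integral basis of $\Ocal_K$ and counting coefficient vectors in expanding cubes. As usual, $f$ is \emph{post-critically finite} if each critical point has a finite forward orbit.

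\begin{theorem}\label{th:main}
Let $K$ be a number field and let $d\geq 2$. For a density-one set of $f\in K(z)$ of degree $d$, the pair $(f,\alpha)$ is eventually stable for every non-periodic $\alpha\in\PP^1(\Kbar)$. It suffices that $f$ not be post-critically finite, and that there be a prime $\pf\nmid d!$ such that
\begin{enumerate}
\item $\pf$ divides $\Res(F_0,F_1)$ exactly once; and
\item the common zero of $F_0$ and $F_1$ modulo $\pf$ is not fixed by $\tilde f$.
\end{enumerate}
\end{theorem}

For example, the theorem applies to $f(z)=z^{d-1}+1+p/z$ for every prime $p>d\geq 2$. The resultant is $\pm p$, and the positive critical point has infinite orbit because $f(z)>z$ for $z>0$.

Theorem~\ref{th:main} comes from a criterion in terms of the $v$-adic Julia set $J_v\subseteq\PP^1(\CC_v)$, the locus where the iterates of $f$ fail to be equicontinuous.

\begin{theorem}\label{th:second}
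Let $K$ be a number field, let $f\in K(z)$ have degree $d\geq 2$, and let $v$ be a finite place of $K$. Assume that
\begin{enumerate}
\item $f$ is not post-critically finite;
\item the residue characteristic $p$ of $v$ exceeds $d$; and
\item there is no finite extension $F/K_v$ with $J_v\subseteq\PP^1(F)$.
\end{enumerate}
Then $\Gal(\Kbar/K(\alpha))$ acts nearly transitively on the backward paths from $\alpha$, for every non-periodic $\alpha\in\PP^1(\Kbar)$.
\end{theorem}

Condition (3) holds as soon as $f$ has a $v$-adically repelling cycle and some iterate, in some coordinate, has reduction of degree at least two (Lemma~\ref{lem:mixed}). We record two consequences. For wandering $\alpha$, the first is the bound of the dynamical Lehmer conjecture along the backward orbit, with a constant depending on $\alpha$. The second is Sookdeo's conjecture~\cite[Conjecture~1.2]{sookdeo}.

\begin{corollary}\label{cor}
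Let $f$ satisfy the conditions of Theorem~\ref{th:main} or of Theorem~\ref{th:second}, and let $\alpha\in\PP^1(\Kbar)$.
\begin{enumerate}
\item If $\alpha$ is not periodic, there is a $c>0$ such that $[K(\beta):K]\geq cd^n$ for all $n$ and all $\beta\in f^{-n}(\alpha)$.
\item Let $S$ be a finite set of places of $K$ containing the archimedean ones, and let $P\in\PP^1(K)$ have infinite forward orbit. Then only finitely many iterated preimages of $\alpha$ are $S$-integral relative to $P$.
\end{enumerate}
\end{corollary}

Although conditions (2) and (3) are local, the proof of Theorem~\ref{th:second} is global. Suppose that $[K(\alpha_n):K(\alpha_{n-1})]<d$. Then the conjugates of $\alpha_n$ lying above a conjugate $y$ of an earlier $\alpha_l$ form a pattern with a great many translates under monodromy. If an element of the decomposition group at $v$ carries $y$ to a nearby vertex $y'$ of the tree, the pattern above $y'$ is determined by the pattern above $y$, according to a rule which is $v$-adically locally constant. The pair of patterns is an algebraic point on a cover of $\PP^1$, and too many of its conjugates then lie on too few sheets of that cover. Condition (3) and quantitative equidistribution supply enough pairs $(y,y')$ to reach a contradiction for a long stretch of levels $n$, and each such stretch supplies the pairs needed for the next.

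We do not settle the conjecture for all non-exceptional maps. Conditions (2) and (3) cannot hold together for a quadratic polynomial, or for a map with potentially good reduction everywhere. Nor do we prove that the arboreal representation has image of finite index.

The plan is as follows. Section~\ref{sec:generic} produces monodromy elements of small support, and involves no arithmetic. Section~\ref{sec:local} studies inverse branches over $\CC_v$, and Section~\ref{sec:conj} proves two estimates on the distribution of Galois conjugates. These are combined in Section~\ref{sec:galois}.

\section{The generic tree}\label{sec:generic}

In this section we work over $\CC$. If $x$ is not a critical value of $f^r$, let $T_r(x)$ be the $d$-branching tree whose $i$th level is $f^{-i}(x)$, for $0\leq i\leq r$. The parent of a vertex is its image under $f$, and its descendants are said to lie \emph{above} it. An automorphism is \emph{supported above} $y$ if it fixes every vertex not above $y$. The monodromy group $\Gamma_r(x)$ of $f^r$ acts on $T_r(x)$. As a group of tree automorphisms, it is the Galois group of $f^r(Z)=z$ over $\Kbar(z)$.

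The use of an infinite critical orbit to produce inertia elements of small support is familiar (see for example~\cite{jkmt}). To deal with decomposable maps we also need a theorem of Pakovich~\cite[Theorem~1.1]{pak}. It says that if $f$ is not a Latt\`es map, and is not conjugate to $z^{\pm d}$ or to a Chebyshev polynomial up to sign, then there is a finite set of rational functions $Y$ such that every non-constant solution $X$ of an equation $X\circ f=A\circ X$ has the form $\eta\circ Y\circ f^k$, with $\eta$ a M\"obius transformation and $k\geq 0$. The excluded maps are all post-critically finite.

\begin{lemma}\label{lem:mono}
Suppose that $f$ is not post-critically finite. Then there is a $b\geq 1$, depending only on $f$, with the following property. If $y$ is a vertex of $T_r(x)$, and $z,z'$ are vertices $b$ levels above $y$ with the same parent, then some element of $\Gamma_r(x)$ supported above $y$ takes $z$ to $z'$.
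\end{lemma}

\begin{proof}
Choose $w$ so far along an infinite critical orbit that $w$ is in the strict forward orbit of every critical point whose orbit meets this one. If $c$ is critical and $f^j(c)=f^i(w)$, then $f^{j'}(c)=w$ for some $j'\geq 1$, and $j=i+j'$ because the orbit is infinite. Hence $f^i$ is unramified over $f^i(w)$, and $w$ is the only point of that fibre which is a critical value of any iterate.

By a \emph{lasso} about $w$ we mean a loop which travels to a point near $w$, circles $w$ once, and retraces its steps. The lassos about $w$ generate a normal subgroup $M_r(x)\subseteq\Gamma_r(x)$. Let $y$ be a vertex at level $i$, and take a lasso about $w$ based at $y$, in general position. Its image under $f^i$ is a lasso about $f^i(w)$ based at $x$. The other lifts of this image are lassos about points which are not critical values of any iterate. So $\Gamma_r(x)$ contains $M_{r-i}(y)$, extended by the identity away from $y$.

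It remains to find $b$ such that $M_b(y)$ is transitive on each set of siblings at level $b$. Let $M_r'(x)$ be the normal subgroup generated by the lassos about $f(w)$. The case $i=1$ above shows that
\[M'_{r+1}(x)=\prod_{y\in f^{-1}(x)}M_r(y).\]
To obtain a family of groups nested in the same way, let $L_r(x)$ be the group of all elements of $\Gamma_r(x)$ which come from a loop $\ell$ with the following property. The loop $\ell$ avoids the forward orbits of the critical values, and for every $i\geq 0$ each lift of $f^i\circ\ell$ under $f^i$, other than $\ell$, is closed and has trivial monodromy under all iterates of $f$. Here we take $x$ and $\ell$ outside the countable union of the grand orbits of the critical points, which is no loss of generality.

Loops with this property are closed under products, inverses, and conjugation by paths. Thus $L_r(x)$ is a normal subgroup of $\Gamma_r(x)$, compatible with change of base point, and $L_{r+1}(x)$ restricts onto $L_r(x)$. If $\ell$ has the property at $y$, then $f\circ\ell$ has it at $f(y)$. Since every loop in general position lifts to closed loops under a given iterate according to its homotopy class in a finitely punctured sphere, the same formal properties hold if loops are taken in the profinite completion, that is, in the inverse limit of the profinite fundamental groups of $\PP^1$ with finitely many points of these grand orbits removed. We adopt this interpretation. In it, the first two paragraphs say that an inertia generator at $w$ has the property. Therefore $M_r(x)\subseteq L_r(x)$, and
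\begin{equation}\label{eq:nest}
L_{r-i}(y)\subseteq L_r(x)\qquad\text{for every vertex $y$ at level $i$},
\end{equation}
the smaller group being extended by the identity. So it is enough to prove the required transitivity for $L_b$ in place of $M_b$.

The orbits of $L_r(x)$ on $f^{-r}(x)$ are blocks for $\Gamma_r(x)$. By L\"uroth's theorem they are the fibres of a rational function $X_r$, independent of $x$. Since $f$ maps $L_{r+1}$-orbits onto $L_r$-orbits, $X_r\circ f$ factors through $X_{r+1}$. By~\eqref{eq:nest}, $X_{r+1}$ factors through $X_r$. Hence $X_r\circ f=A_r\circ X_r$ for some rational function $A_r$.

An $L_{i+j}$-orbit maps under $f^j$ onto an $L_i$-orbit, and by~\eqref{eq:nest} each fibre contains an $L_j$-orbit. So $\deg X_{i+j}\geq\deg X_i\deg X_j$. Also $\deg X_r\geq 2$ once $w$ is a critical value of $f^r$, and so the degrees are unbounded. By Pakovich's theorem some $X_b$ factors through $f$, which says that siblings at level $b$ lie in the same $L_b$-orbit.
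\end{proof}

\section{Inverse branches over a local field}\label{sec:local}

We now assume the hypotheses of Theorem~\ref{th:second}. Fix an embedding $\Kbar\subseteq\CC_v$, with $|p|=1/p$. Let $G=\Gal(\Kbar/K)$, and let $G_v\subseteq G$ be the decomposition group, which acts on $\CC_v$ by isometries.

We are free to enlarge $K$ and to change coordinates. Since $f$ has a $v$-adically non-repelling fixed point~\cite[Chapter~4]{ben}, we may put it at $\infty$ and rescale so that $|f(z)|\geq|z|$ for $|z|\geq 1$. The open unit disk then contains $J_v$, and contains its own preimage. We may also assume that $\alpha\in K$. From now on a \emph{disk} is a closed disk, of radius in $|\CC_v^*|$, inside the open unit disk. We use the same symbol for the associated Berkovich disk.

We need the following standard facts~\cite[Chapter~10]{br}. There is a probability measure $\mu$ on the Berkovich line with $f^*\mu=d\mu$, whose support $\Jcal$ is compact, is totally invariant, and meets $\PP^1(\CC_v)$ in $J_v$. The forward images of any open set meeting $\Jcal$ cover $\Jcal$. The set $J_v$, being non-empty, is infinite.

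An \emph{inverse branch} of $f^j$ on a disk $B$ is an analytic function $\phi$ on $B$ with $f^j\circ\phi=\mathrm{id}$. Such a function multiplies all distances by a constant, and maps $B$ onto a disk. Distinct branches of $f^j$ have disjoint images, and $\mu(\phi(U))=d^{-j}\mu(U)$ for Borel sets $U\subseteq B$. A finite \'etale Galois cover of a disk, of degree prime to $p$, is trivial~\cite[Theorem~6.3.2]{berk}. As $p\nmid d!$, it follows that \emph{a disk containing no critical value of $f$ carries $d$ inverse branches of $f$}. By induction, a disk containing no critical value of $f^r$ carries $d^r$ inverse branches of $f^r$.

Choose $j_0$ with $(2d-2)\sum_{j\geq j_0}d^{-j}\leq 1/4$. Fix a disk $\Delta$, centred at a point of $J_v$, which contains no critical value of $f^{j_0}$. Let $\Delta'$ and $\Delta''$ be the disks with the same centre and with radius multiplied by $|p|$ and $|p|^2$, and put $\kappa=\mu(\Delta'')>0$. Let $\Phi_j$ be the set of inverse branches of $f^j$ on $\Delta$, and for $k\geq 1$ let
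\[\Phi(k)=\bigcup_{k/2\leq j\leq k}\Phi_j,\qquad\text{so that }\#\Phi(k)\leq 2d^k.\]
The letters $c$ and $C$ denote positive constants, which may change from line to line, depending only on $K$, $f$, $v$, $\alpha$ and $\Delta$. The first part of the next lemma adapts the count of inverse branches used by Lyubich~\cite{lyu} over $\CC$.

\begin{lemma}\label{lem:cover}
\begin{enumerate}
\item The union of the $\phi(\Delta'')$, for $\phi\in\Phi(k)$, has measure at least $1-Ce^{-ck}$.
\item For every $\epsilon>0$ there is an $L\geq 1$ such that at least $d^{(1-\epsilon)L}$ branches $\phi\in\Phi_L$ satisfy $\phi(\Delta)\subseteq\Delta$.
\item No open subgroup of $G_v$ stabilizes all of the disks $\phi(\Delta)$, for $\phi\in\bigcup_j\Phi_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\zeta_0$ be a random point with law $\mu$, and let $\zeta_{i+1}$ be a random preimage of $\zeta_i$, weighted by multiplicity. Each $\zeta_i$ has law $\mu$. At the first time $i$ with $\zeta_i\in\Delta''$ we begin a \emph{trial}, setting $\phi_0=\mathrm{id}$. As long as $\phi_j(\Delta)$ contains no critical value of $f$, the branch $\phi_j$ has $d$ lifts to $\Phi_{j+1}$. Exactly one of them, $\phi_{j+1}$, has $\zeta_{i+j+1}\in\phi_{j+1}(\Delta'')$, and each is equally likely. If $\phi_j(\Delta)$ does contain a critical value, the trial \emph{fails with duration $j$}, and we wait for the next visit to $\Delta''$ to begin another.

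At most $2d-2$ elements of $\Phi_j$ cause a failure, and none do if $j<j_0$. So a trial fails with duration $j$ with probability at most $(2d-2)d^{-j}$, and fails at all with probability at most $1/4$. Finitely many forward images of $\Delta''$ cover $\Jcal$, so the waiting times have uniformly exponential tails. For small $\lambda>0$ we thus have, conditionally on the past,
\[\EE\big(e^{\lambda\cdot\text{wait}}\big)\leq 2,\qquad \EE\big(e^{\lambda\cdot\text{duration}}\,1_{\text{failure}}\big)\leq 1/3.\]
The starting time $\tau$ of the trial which never fails therefore satisfies $\EE e^{\lambda\tau}\leq 2\sum_{i\geq 0}(2/3)^i=6$. If $\tau\leq k/2$ then $\zeta_k$ lies in the union in (1), and so (1) follows from Markov's inequality.

Now let $B$ be a disk with $\mu(B)>0$, and let $k$ be large. The disks $\phi(\Delta)$ with $\phi\in\Phi(k)$ have measure less than $\mu(B)$, so those which meet $B$ are contained in it. By (1) these cover at least half of the measure of $B$. Taking $B=\Delta$, we find an $L\in[k/2,k]$ for which at least $d^L/(2k)$ elements of $\Phi_L$ map $\Delta$ into itself. This gives (2).

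Finally, suppose that $\Gal(\overline{K}_v/F)$ stabilizes every $\phi(\Delta)$, with $F/K_v$ finite. Enlarge $F$ to contain a point $a\in\Delta$. For $\phi\in\Phi_j$, the point $\phi(a)$ is the only solution of $f^j(z)=a$ in $\phi(\Delta)$, so it lies in $F$. By the previous paragraph, every disk about a point of $J_v$ now meets $F$. As $F$ is closed, $J_v\subseteq F$, contrary to hypothesis.
\end{proof}

\section{The distribution of conjugates}\label{sec:conj}

Fix a backward path $(\alpha_n)$ from $\alpha$. Let $O_n$ be the $G$-orbit of $\alpha_n$, and put
\[N_n=\#O_n,\qquad t_n=\log_dN_n.\]
Each ratio $N_n/N_{n-1}$ is an integer between $1$ and $d$. Because $\alpha$ is not periodic, the $\alpha_n$ are finite and distinct. We write $h$ for the absolute logarithmic Weil height and $\hat h$ for the canonical height of $f$. Since $\hat h(\alpha_n)=d^{-n}\hat h(\alpha)$, we have $h(\alpha_n)\leq C$, and so $N_n\to\infty$ by Northcott's theorem.

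Probabilities will now refer to a Haar-random $\sigma\in G$, and we write $x_n=\sigma\alpha_n$. For a place $w$ of $K$, let $n_w=[K_w:\QQ_w]/[K:\QQ]$.

Our first estimate is a conditional form of the quantitative equidistribution theorem of Favre and Rivera-Letelier~\cite{frl}, and is proved by their method.

\begin{lemma}\label{lem:equi}
Let $m\leq n$, let $R=N_n/N_m$, let $k\geq 1$, and let $\Psi\subseteq\bigcup_{j\leq k}\Phi_j$. If $A$ is an event depending only on $x_m$, then
\[\Pr\Big(A\text{ and }x_n\in\bigcup_{\phi\in\Psi}\phi(\Delta')\Big)\geq\Pr(A)\,\mu\Big(\bigcup_{\phi\in\Psi}\phi(\Delta'')\Big)-C\sqrt{\frac{\#\Psi\,(k+\log R)}{R}}.\]
\end{lemma}

\begin{proof}
Let $g_w$ be the normalized Arakelov--Green function of $f$ at $w$ \cite[Chapter~10]{br}. Given $x_m=x$, the point $x_n$ is uniformly distributed on a set $Z_x$ of size $R$. Put
\[\mathcal{E}_w=\frac{1}{N_mR^2}\sum_{x\in O_m}\ \sum_{y\neq y'\in Z_x}g_w(y,y').\]
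The set of pairs here is $G$-stable, so the product formula gives $\sum_wn_w\mathcal{E}_w\leq 2\hat h(\alpha_n)\leq C/R$. By Baker's theorem~\cite{baker}, the sum of $g_w$ over the pairs of distinct elements of any $R$-element set is at least $-C_wR\log R$, where $C_w=0$ for almost all $w$. Hence $\mathcal{E}_v\leq C(1+\log R)/R$.

We next recall some local potential theory from~\cite{frl, br}. On the Berkovich line we have $g_v(y,y')=-\log\|y,y'\|+u(y)+u(y')$, where $\|\cdot,\cdot\|$ extends the chordal metric and $u$ is bounded and H\"older continuous. Specifically, let $y^\rho$ be the Berkovich point given by the chordal disk of radius $\rho<1$ about $y$. Then $\|y^\rho,y'^\rho\|=\max\{\|y,y'\|,\rho\}$ and $|u(y^\rho)-u(y)|\leq C\rho^c$. If $\nu$ is a probability measure on finitely many such points, and $\psi$ is continuous, piecewise affine on a finite subtree, and locally constant off it, then
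\begin{equation}\label{eq:cs}
\Big|\int\psi\,d\nu-\int\psi\,d\mu\Big|^2\leq\langle\psi,\psi\rangle\iint g_v\,d\nu\,d\nu.
\end{equation}
This is the Cauchy--Schwarz inequality for the Dirichlet form $\langle\psi,\psi\rangle=\int(\psi')^2$.

Since $f$ is Lipschitz for the chordal metric, the disks $\phi(\Delta'')$ with $\phi\in\Psi$ have radius at least $e^{-Ck}$. Choose $\rho$ smaller than these radii, with $\rho^c\leq 1/R$ and $\log(1/\rho)\leq C(k+\log R)$. Let $\nu_x$ be the average of the point masses at $y^\rho$, for $y\in Z_x$. Separating the diagonal terms gives
\[\EE\iint g_v\,d\nu_{x_m}\,d\nu_{x_m}\leq\mathcal{E}_v+C\rho^c+\frac{\log(1/\rho)+C}{R}\leq C\,\frac{k+\log R}{R}.\]

For $\phi\in\Psi$, take the function equal to $1$ on $\phi(\Delta'')$, to $0$ outside $\phi(\Delta')$, and affine in the logarithm of the distance to the centre in between. Let $\psi$ be the maximum of these functions. Then $\langle\psi,\psi\rangle\leq\#\Psi/\log p$ and $\psi(y^\rho)=\psi(y)$. By~\eqref{eq:cs}, the mean square of $\EE(\psi(x_n)\mid x_m)-\int\psi\,d\mu$ is at most $C\#\Psi(k+\log R)/R$. Integrating over $A$ proves the lemma.
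\end{proof}

In particular, let $E\subseteq\PP^1(\CC_v)$ be finite, and let $1\leq k\leq t_n/2$. A point of $E$ lies in at most one $\phi(\Delta)$ for each $j$. So discarding those $\phi\in\Phi(k)$ for which $\phi(\Delta)$ meets $E$ costs measure at most $2d^{-k/2}\#E$. Lemma~\ref{lem:cover}(1) and Lemma~\ref{lem:equi}, with $m=0$, now give
\begin{equation}\label{eq:most}
\Pr\big(x_n\in\phi(\Delta')\text{ for some }\phi\in\Phi(k)\text{ with }\phi(\Delta)\cap E=\emptyset\big)\geq 1-C(1+\#E)e^{-ck}.
\end{equation}

The second estimate says that the conjugates of a point cannot crowd onto a few sheets of a cover. It is in the spirit of Bombieri's work on Weil's decomposition theorem~\cite{bom}, and we prove it with an interpolation determinant, a device due to Laurent~\cite{laurent}.

\begin{lemma}\label{lem:det}
Let $\xi,\theta\in\Kbar$, and suppose that the numbers $\xi^i\theta^j$, for $0\leq i<D_0$ and $0\leq j<D$, are linearly independent over $K$. Let $B'\subseteq B$ be disks whose radii have ratio $|p|$, and let $\theta_1,\dots,\theta_W$ be analytic functions on $B$ bounded by $1$. Suppose that, with probability at least $\beta$, we have $\sigma\xi\in B'$ and $\sigma\theta=\theta_k(\sigma\xi)$ for some $k$. Then
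\[\frac{\beta^2D}{W}\leq C\left(h(\xi)+\frac{Dh(\theta)+\log(2D_0D)}{D_0}\right).\]
\end{lemma}

\begin{proof}
Let $R=D_0D$. By linear independence there are $\sigma_1,\dots,\sigma_R\in G$ for which the determinant $\Lambda$ of the matrix with rows $(\sigma_a(\xi^i\theta^j))_{i,j}$ is non-zero. At every place $w$ we have
\[\log|\sigma\Lambda|_w\leq\sum_{a=1}^R\big(D_0\log^+|\sigma\sigma_a\xi|_w+D\log^+|\sigma\sigma_a\theta|_w\big),\]
provided that we add $\log R!$ on the right when $w$ is archimedean.

At $v$ we can do better. Assign each row for which $\sigma\sigma_a$ has the stated property to one suitable index $k$, and let $m_k$ be the number of rows assigned to $k$. Let $u$ be an affine coordinate identifying $B$ with the closed unit disk and $B'$ with $|u|\leq|p|$. A row assigned to $k$ has the form $\sum_{e\geq 0}u^e\mathbf{c}_{k,e}$, where $|u|\leq|p|$ and the vectors $\mathbf{c}_{k,e}$ are integral and do not depend on the row. Expand the determinant multilinearly. A term vanishes unless the rows assigned to each $k$ use distinct exponents $e$. So the bound at $v$ improves by $\frac12\sum_km_k(m_k-1)\log p$.

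Each $\sigma\sigma_a$ is Haar-distributed, so $\EE\sum_km_k\geq\beta R$. By convexity, $\EE\sum_km_k(m_k-1)\geq\beta^2R^2/W-R$. Averaging over $\sigma$ and applying the product formula, we obtain
\[\frac{n_v\log p}{2}\left(\frac{\beta^2R^2}{W}-R\right)\leq R\big(D_0h(\xi)+Dh(\theta)+\log R\big).\]
Now divide by $RD_0$.
\end{proof}

\section{The action of Galois}\label{sec:galois}

Call a level $n$ \emph{deficient} if $N_n<dN_{n-1}$. We must show that only finitely many levels are deficient. For $l\leq n$, put
\[s(l,n)=\sum_{\substack{l<i\leq n\\ i\text{ deficient}}}\frac{N_{i-1}}{N_l}.\]
For $\gamma\in G_v$, put $a_n(\gamma)=\Pr(\gamma x_n=x_n)$. The difference $a_m(\gamma)-a_{m+1}(\gamma)$ is the probability that $\gamma$ fixes $x_m$ but moves $x_{m+1}$. It is zero if $N_{m+1}=N_m$.

The next lemma is the heart of the argument. It is important that its constants do not depend on $\gamma$.

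\begin{lemma}\label{lem:key}
There are constants $c_1>0$ and $C_1\geq 1$ with the following property. Let $\gamma\in G_v$, let $m<l\leq n$, let $\lambda\geq 1$, and suppose that
\[a_m(\gamma)-a_{m+1}(\gamma)\geq d^{-\lambda}\qquad\text{and}\qquad s(l,n)+(n-m)+\lambda\leq c_1t_m.\]
Then $s(l,n)\leq C_1\big(l-m+\lambda+\log(n-m)\big)$.
\end{lemma}

\begin{proof}
Write $r=n-m$ and $s=s(l,n)$.

\emph{Step 1: choosing a disk and a pair.} Let $E$ be the set of critical values of $f^r$, so that $\#E\leq 2dr$. Choose $k\leq C(\lambda+\log r)$ for which the error term in~\eqref{eq:most} is at most $d^{-\lambda}/2$. If $c_1$ is small then $k\leq t_m/2$, so~\eqref{eq:most} applies to $x_m$. By the pigeonhole principle there is a $\phi\in\Phi(k)$ such that $B=\phi(\Delta)$ misses $E$ and such that, with probability at least $d^{-\lambda-k}/4$,
\[x_m\in B'=\phi(\Delta'),\qquad\gamma x_m=x_m,\qquad\gamma x_l\neq x_l.\]
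Since $\gamma$ fixes a point of $B$, we have $\gamma B=B$.

Consider the $G$-stable set of pairs $(y,y')\in O_l^2$ with the same image in $O_m$. It has at most $d^{l-m}N_l$ elements. Call such a pair \emph{special} if this image lies in $B'$ and $y'=\gamma y\neq y$. There are at least $d^{-\lambda-k}N_l/4$ special pairs. Hence there is a special pair $(y_0,y_0')$ such that $(\sigma y_0,\sigma y_0')$ is special with probability $\beta$, where
\begin{equation}\label{eq:beta}
\log(1/\beta)\leq C(l-m+\lambda+\log r).
\end{equation}
Let $\xi\in O_m\cap B'$ be the common image of $y_0$ and $y_0'$.

\emph{Step 2: the tree of branches.} The inverse branches of $f^i$ on $B$, for $i\leq r$, form a $d$-branching tree $\Tcal$. Evaluation at any $x\in B$ identifies $\Tcal$ with the preimage tree $T_r(x)$. The leaves of $\Tcal$ are the roots of $f^r(Z)=z$, so the Galois group $\Acal$ of this equation over $K(z)$ acts on $\Tcal$. It contains the monodromy group of Section~\ref{sec:generic}. We make two observations.

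(i) If $x\in B\cap\Kbar$ and $\sigma x\in B$, then the map $\sigma:T_r(x)\to T_r(\sigma x)$ corresponds to an element of $\Acal$. Indeed, the orderings of the fibres of $f^r$ form a finite \'etale cover of $\PP^1\setminus E$, whose $K$-irreducible components are disjoint. An ordering of the leaves of $\Tcal$ is a generic point of one component, and the stabilizer of this component in the symmetric group is $\Acal$. The values of this ordering at $x$ and at $\sigma x$ both lie on that component, which $\sigma$ preserves.

(ii) If $x\in B$ is fixed by $\gamma$, then the action of $\gamma$ on $T_r(x)$ corresponds to the permutation $\gamma_*:\chi\mapsto\gamma\circ\chi\circ\gamma^{-1}$ of $\Tcal$, which does not depend on $x$.

For $y\in O_l$, let $S(y)$ be the set of points of $O_n$ above $y$. Let $I$ and $I'$ be the sets of leaves of $\Tcal$ which evaluate at $\xi$ to $S(y_0)$ and $S(y_0')$. They lie above distinct vertices of level $l-m$. Let $W$ be the size of the $\Acal$-orbit of $I$, and let $D$ be the size of the $\Acal$-orbit of $I\cup I'$.

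\emph{Step 3: counting translates.} A translate of $I$, or of $I'$, is determined by a vertex of level $l-m$ together with, for each deficient $i\in(l,n]$, a subset of the children of each of $N_{i-1}/N_l$ vertices. So $D\leq(d^r2^{ds})^2$, whence
\begin{equation}\label{eq:upper}
\log D\leq C(s+r).
\end{equation}

For a lower bound, let $\Acal'\subseteq\Acal$ be the subgroup supported above the vertex corresponding to $y_0'$. For $l\leq i\leq n$, let $I_i'$ be the projection of $I'$ to level $i-m$. It has $N_i/N_l$ elements. Let $e_i$ be the size of the $\Acal'$-orbit of $I_i'$, so that $e_i\geq e_{i-1}$.

Suppose that $i\geq l+b$ is deficient. Then each vertex of $I'_{i-1}$ has a child in $I_i'$ and a child outside it. By Lemma~\ref{lem:mono}, for each vertex of $I'_{i-b}$ there is an element of $\Acal'$, supported above that vertex, which does not preserve $I_i'$. These elements have disjoint supports and fix $I'_{i-b}$, so
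\[e_i\geq 2^{N_{i-b}/N_l}e_{i-b}.\]
We have $N_{i-b}\geq d^{1-b}N_{i-1}$, and the levels $i<l+b$ contribute at most $d^{b-1}$ to $s$. Multiplying the inequalities over the best residue class of $i$ modulo $b$, we obtain $\log_2e_n\geq d^{1-b}s/b-1$.

The group $\Acal'$ fixes $I$, so the ordered pair $(I,I')$ has at least $We_n$ translates. Each translate is determined up to order by its union. Hence $D\geq We_n/2$, and
\begin{equation}\label{eq:lower}
\log(D/W)\geq cs-C.
\end{equation}

\emph{Step 4: the determinant.} For a set $U$ of leaves and an integer $q$, the function $\theta_U=\prod_{\chi\in U}(q-\chi)$ is analytic on $B$ and bounded by $1$. Distinct sets $U$ give distinct polynomials in $q$, of degree at most $d^r$. So we may fix $0\leq q\leq D^2d^r$ such that the $D$ translates of $I\cup I'$ give distinct functions. The irreducible polynomial $P(z,\Theta)\in K[z,\Theta]$ satisfied by $\theta_{I\cup I'}$ then has degree $D$ in $\Theta$. Normalize the height on algebraic functions so that $z$ has height $1$. Each $q-\chi$ has height $d^{-r}$, so $\theta_{I\cup I'}$ has height at most $1$, which means that $\deg_zP\leq D$.

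Put
\[\theta=\theta_{I\cup I'}(\xi)=\prod_{y\in S(y_0)\cup S(y_0')}(q-y),\qquad D_0=(Dd^r)^3.\]
Then $h(\theta)\leq d^r(\log(D^2d^r)+C)$, so that $Dh(\theta)\leq CD_0$. If $c_1$ is small, \eqref{eq:upper} gives $[K(\xi):K]=N_m>2D_0D$. It follows that the $\xi^i\theta^j$ with $i<D_0$ and $j<D$ are linearly independent over $K$. For if $Q(\xi,\theta)=0$ were a non-trivial relation, then $\Res_\Theta(P,Q)$ would be a non-zero polynomial of degree at most $D_0D+D^2$ vanishing at $\xi$.

Now suppose that $(\sigma y_0,\sigma y_0')$ is special. Then $\sigma\xi$ lies in $B'$ and is fixed by $\gamma$. By (i), the set $S(\sigma y_0)=\sigma S(y_0)$ corresponds to an $\Acal$-translate $I_1$ of $I$. By (ii), the set $S(\sigma y_0')=\gamma S(\sigma y_0)$ corresponds to $\gamma_*I_1$. Thus
\[\sigma\theta=\theta_{I_1\cup\gamma_*I_1}(\sigma\xi),\]
and there are only $W$ possibilities for $I_1$. Since $h(\xi)\leq C$, Lemma~\ref{lem:det} gives $\beta^2D/W\leq C$. Together with~\eqref{eq:beta} and~\eqref{eq:lower}, this proves the lemma.
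\end{proof}

So one level at which $\gamma$ begins to move many points protects a long stretch of later levels.

\begin{lemma}\label{lem:window}
There are constants $0<\epsilon<\delta\leq 1/10$ and $t_*$ with the following property. If $t_m\geq t_*$, and if $a_m(\gamma)-a_{m+1}(\gamma)\geq N_m^{-\epsilon}$ for some $\gamma\in G_v$, then no level $n$ with $\delta t_m\leq n-m\leq 10\delta t_m$ is deficient.
\end{lemma}

\begin{proof}
Choose $\delta\leq 1/10$ with $(20dC_1+12)\delta\leq c_1$, and let $\epsilon=\delta/(2C_1)$. Write $t=t_m$ and $s_0=20C_1\delta t$, and suppose that $n$ is a deficient level in the stated range. For large $t$, Lemma~\ref{lem:key} applies, with $\lambda=\epsilon t$, to every $l\in(m,n]$ with $s(l,n)\leq ds_0+1$.

Suppose first that $s(m+1,n)\leq s_0$. Taking $l=m+1$ gives $s(m+1,n)\leq\delta t/2+C\log t$. On the other hand, let $j$ be the number of levels strictly between $m+1$ and $n$ which are not deficient. Each of the others contributes at least $1$ to $s(m+1,n)$, and level $n$ contributes at least $d^j\geq j+1$. So $s(m+1,n)\geq n-m-1\geq\delta t-1$, a contradiction for large $t$.

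Suppose instead that $s(m+1,n)>s_0$. Since $s(n,n)=0$ and $s(l-1,n)\leq ds(l,n)+1$, some $l>m$ has $s_0<s(l,n)\leq ds_0+1$. Then $s_0\leq C_1(10\delta t+\epsilon t+\log t)$, which is again false for large $t$.
\end{proof}

Fix these $\epsilon$ and $\delta$. We next find an element $\gamma$ which moves enough points for Lemma~\ref{lem:window} to apply, but which fixes enough of them to be used again later.

\begin{lemma}\label{lem:gamma}
For infinitely many $k$ there is a $\gamma\in G_v$ such that
\begin{enumerate}
\item $\gamma$ stabilizes $\phi(\Delta)$ for all $\phi\in\Phi_j$ with $j<k$, but fixes no point of $\phi_*(\Delta)$ for some $\phi_*\in\Phi_k$;
\item $a_n(\gamma)\geq 1-\kappa/4$ whenever $t_n\leq 4k^2$; and
\item $a_{m_0}(\gamma)-a_{m_0+1}(\gamma)\geq N_{m_0}^{-\epsilon}$ for some $m_0$ with $k^2\leq t_{m_0}\leq 2k^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a large $n_0$. Let $H_k\subseteq G_v$ be the subgroup which fixes $O_{n_0}$ pointwise and stabilizes $\phi(\Delta)$ for all $\phi\in\Phi_j$ with $j<k$. An isometry fixing a point of a disk stabilizes that disk, so $H_k$ is open. By Lemma~\ref{lem:cover}(3) we have $H_k\neq H_{k+1}$ for infinitely many $k$. Any $\gamma\in H_k\setminus H_{k+1}$ satisfies (1). Write $a_n=a_n(\gamma)$.

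Suppose that $\gamma$ fixes $x_{i-1}$, and that $x_i\in\phi(\Delta)$ with $\phi\in\Phi_j$ and $1\leq j<k$. Then $\gamma$ fixes $x_i$, because $f$ is injective on the $\gamma$-stable disk $\phi(\Delta)$. Applying~\eqref{eq:most} with $\min\{k-1,\lfloor t_i/2\rfloor\}$ in place of $k$, we get
\[a_{i-1}-a_i\leq C(e^{-ck}+e^{-ct_i})\qquad(i>n_0).\]
The left side vanishes unless $N_i\geq 2N_{i-1}$, and $a_{n_0}=1$. Summing gives $1-a_n\leq C(t_ne^{-ck}+e^{-ct_{n_0}})$. This proves (2), if first $n_0$ and then $k$ is taken large.

Let $m'$ and $m''$ be the first levels with $t_{m'}\geq k^2$ and $t_{m''}\geq 2k^2$. Apply Lemma~\ref{lem:equi} to these two levels, with $\Psi=\{\phi_*\}$ and with $A$ the event that $\gamma$ fixes $x_{m'}$. For large $k$ we obtain
\[a_{m'}-a_{m''}\geq\tfrac34\kappa d^{-k}-Ckd^{-k^2/2}\geq\tfrac12\kappa d^{-k}.\]
At most $Ck^2$ of the differences $a_m-a_{m+1}$ with $m'\leq m<m''$ are non-zero. So one of them is at least $cd^{-k}/k^2$, which exceeds $d^{-\epsilon k^2}$ for large $k$. This proves (3).
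\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:second}]
Let $L$ be given by Lemma~\ref{lem:cover}(2). Take a large $k>L$, with $\gamma$, $\phi_*$ and $m_0$ as in Lemma~\ref{lem:gamma}. Write $a_n=a_n(\gamma)$, $t=t_{m_0}$, and $m_1=m_0+\lceil\delta t\rceil$. Then $k^2\leq t_{m_1}\leq 2t\leq 4k^2$. Lemma~\ref{lem:equi}, with $\Psi=\{\mathrm{id}\}$, gives $\Pr(x_{m_1}\in\Delta)\geq\kappa/2$. So at least $\kappa N_{m_1}/4$ points of $O_{m_1}\cap\Delta$ are fixed by $\gamma$.

We claim that no level beyond $m_1$ is deficient. If not, let $n$ be the first. Lemma~\ref{lem:window}, applied at $m_0$, shows that $n-m_1\geq 8\delta t$. For $m_1\leq i<n$ we have $N_i=d^{i-m_1}N_{m_1}$, so $O_i$ is the full preimage of $O_{m_1}$.

If $x\in\Delta$ is fixed by $\gamma$, then so is $\phi(x)$ for every $\phi\in\Phi_L$, while $\phi_*(x)$ is not. Let $i=m_1+jL$, with $j\geq 0$ and $i+k<n$. By the choice of $L$, at least $\frac{\kappa}{4}d^{-\epsilon jL}N_i$ points of $O_i\cap\Delta$ are fixed by $\gamma$, and each has a preimage in $O_{i+k}$ which is moved. Hence $a_i-a_{i+k}\geq\frac{\kappa}{4}d^{-\epsilon jL-k}$. So there is an $m\in[i,i+k)$ with
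\begin{equation}\label{eq:again}
a_m-a_{m+1}\geq\frac{\kappa}{4k}d^{-\epsilon jL-k}\geq d^{-\epsilon(k^2+jL)}\geq N_m^{-\epsilon}.
\end{equation}

It remains to choose $j$. Put $T=t_{n-1}$. Then $T\geq k^2$, so $k<\delta T$. Also
\[2\delta T\leq 4\delta t+2\delta(n-m_1)<n-m_1.\]
We may therefore take the largest $j\geq 0$ with $m_1+jL\leq n-2\delta T$, and then $i+k<n$. The resulting $m$ satisfies $\delta T\leq n-m\leq 3\delta T$ and $T/2\leq t_m\leq T$. Thus $\delta t_m\leq n-m\leq 6\delta t_m$. By~\eqref{eq:again} and Lemma~\ref{lem:window}, the level $n$ is not deficient. This contradiction proves the claim.

Since $G$ is compact, the orbit of $(\alpha_n)$ consists of all backward paths which pass through $O_{m_1}$ at level $m_1$. This orbit is open. The path was arbitrary and the space of backward paths is compact, so there are finitely many orbits.
\end{proof}

To deduce Theorem~\ref{th:main} we need a way to check condition (3). We now drop the assumptions made at the start of Section~\ref{sec:local}.

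\begin{lemma}\label{lem:mixed}
Suppose that $f$ has a repelling periodic point in $\PP^1(\CC_v)$, and that some iterate of $f$, in some coordinate over $\overline{K}_v$, has reduction of degree at least $2$. Then $J_v\not\subseteq\PP^1(F)$ for every finite extension $F/K_v$.
\end{lemma}

\begin{proof}
The Gauss point of that coordinate is a repelling periodic point of type II. Repelling periodic points of either type lie in $\Jcal$ \cite[Chapter~10]{br}. So $J_v$ is non-empty, hence dense in $\Jcal$, and $\Jcal$ contains a non-classical point. But $\PP^1(F)$ is compact, and so is closed in the Berkovich line.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $\pf$ satisfy (1) and (2), and let $v$ be the corresponding place. The degree of the common factor of the reduced forms is the corank of their Sylvester matrix, which is $1$. After a change of coordinates over $\Ocal_v$, the common zero is $0$ and $\tilde f(0)=1$. By Hensel's lemma and a translation, we may write $F_1=XQ_1$ and $F_0=XQ_0+\pi YQ_1$, with $|\pi|<1$. Here $g=[Q_0:Q_1]$ has degree $d-1$ and good reduction $\tilde f$, and $Q_1(0,1)$ is a unit. Thus
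\begin{equation}\label{eq:normal}
f(z)=g(z)+\frac{\pi}{z},\qquad\Res(F_0,F_1)=\pm\pi\,Q_1(0,1)^2\Res(Q_0,Q_1),
\end{equation}
and $\pi$ is a uniformizer.

Since $g(0)$ is a unit, the equation $z(g(z)-z)+\pi=0$ has a root with $|z|=|\pi|$. This is a fixed point of $f$, and its multiplier $g'(z)-\pi/z^2$ has absolute value $|\pi|^{-1}>1$. If $d\geq 3$ then $\deg\tilde f\geq 2$, and Lemma~\ref{lem:mixed} applies.

If $d=2$, then $g\in\mathrm{PGL}_2(\Ocal_v)$ is a chordal isometry, and $0$ has some exact period $j\geq 2$ under $\tilde f$. In particular $g^j(0)\in\pi\Ocal_v$. Outside the residue class of $0$, the maps $f$ and $g$ agree to within chordal distance $|\pi|$. For $|u|=1$ we therefore have
\[f^j(\sqrt\pi\,u)=\sqrt\pi\,\eta\left(g'(0)u+\frac1u\right)+O(\pi),\]
where $\eta=(g^{j-1})'(g(0))$ and $g'(0)$ are units. So $f^j$ has reduction of degree $2$ in the coordinate $u$, and Lemma~\ref{lem:mixed} applies again. In both cases Theorem~\ref{th:second} shows that the stated conditions suffice.

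We turn to the density. Conditions (1) and (2) are congruences modulo $\pf^2$. Let $q$ be the norm of $\pf$. Modulo $\pf$ there are $q+1$ choices for the common zero. For each, there are $q^{2d}(1+O(1/q))$ pairs of coprime forms of degree $d-1$ whose ratio does not fix it. By~\eqref{eq:normal}, the resultant has non-zero gradient at each resulting point, so a proportion $1-1/q$ of the lifts satisfy (1). The conditions at $\pf$ thus have density $1/q+O(1/q^2)$. The sum over $\pf$ diverges, and so by the Chinese remainder theorem they hold at some $\pf\nmid d!$ for a set of density one.

Finally, the post-critically finite maps of degree $d$ over $K$, other than flexible Latt\`es maps, lie in finitely many conjugacy classes over $\Kbar$~\cite{bijl}. The flexible Latt\`es maps form at most a curve in the moduli space, which has dimension $2d-2\geq 2$. So the coefficient vectors of all these maps lie in a proper subvariety, and have density zero.
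\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Part (1) is equivalent to eventual stability, by~\cite[Proposition~2.1]{jl}. Sookdeo~\cite[Theorems~2.5 and~2.6]{sookdeo} proved that (2) holds for every eventually stable pair (see also~\cite[Theorem~3.1]{jl}). This covers non-periodic $\alpha$, after enlarging $K$. If $\alpha$ is periodic then, as noted in~\cite{jl}, its backward orbit is the union of its cycle and the backward orbits of finitely many non-periodic points.
\end{proof}

\end{document}
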